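\documentclass[12pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\ee}{\mathbf{e}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ov}{\operatorname{ov}}
\newcommand{\rad}{\operatorname{rad}}

\newtheorem{thm}{Theorem}
\newtheorem{lmm}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}

\title{Large critical percolation clusters in hyperbolic groups
converge to Brownian trees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Consider critical bond percolation on any Cayley graph of a non-elementary
hyperbolic group or, more generally, of an acylindrically hyperbolic group. We
prove that the cluster of the origin has exactly $n$ vertices with probability
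asymptotic to $An^{-3/2}$. Conditioned on this event and rescaled by $\sqrt n$,
it converges to the Brownian continuum random tree, for the chemical distance,
the effective resistance and the word metric. The proof rests on
\begin{itemize}
\item the Aizenman--Barsky lower bound on the magnetization,
\item the invariance of the cluster under a change of root,
\item hyperbolicity, which lets us cut the cluster into independent blocks.
\end{itemize}
We also obtain the exact asymptotics of the one-arm probability.
\end{abstract}

\section{Introduction}

\subsection{Critical percolation in hyperbolic groups}

Let $\Gamma$ be a group with identity $o$, and let $S\not\ni o$ be a finite
symmetric generating set. Let $G$ be the Cayley graph, with edges $\{g,gs\}$ and
graph distance $d_G$. Keep each edge independently with the critical probability
$p=p_c(G)$. We study the connected component $K$ of $o$, viewed as a subgraph of
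$G$, and write $|K|$ for its number of vertices.

Throughout, $\Gamma$ is \emph{acylindrically hyperbolic} \cite{Osin}. What we
need from this notion is recalled in Section~\ref{sec:hyp}. The basic examples
are the non-elementary Gromov-hyperbolic groups, such as fundamental groups of
closed hyperbolic manifolds. The class also contains the non-elementary
relatively hyperbolic groups, most mapping class groups, and
$\mathrm{Out}(F_n)$ for $n\ge2$. All these groups are nonamenable, so that
$0<p<1$.

Our main results use only the following two facts about critical percolation.
The first is due to Benjamini, Lyons, Peres and Schramm. The second is the
Aizenman--Barsky bound, see \cite{AV} for transitive graphs.

\begin{thm}[\cite{BLPS,AB,AV}]\label{thm:AB}
The cluster $K$ is almost surely finite, and
$$\inf_{0<h\le1}h^{-1/2}\bigl(1-\E[e^{-h|K|}]\bigr)>0 .$$
\end{thm}

\subsection{Main results}

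Mean-field theory predicts that $K$ behaves like a critical Galton--Watson tree
with finite variance. Our first result confirms this for the law of its size.

\begin{thm}\label{thm:size}
There is $A\in(0,\infty)$ such that $\P(|K|=n)\sim A\,n^{-3/2}$ as
$n\to\infty$.
\end{thm}

Let $\ee$ be a normalized Brownian excursion, and for $0\le s\le t\le 1$ put
$$d_\ee(s,t)=d_\ee(t,s)=\ee_s+\ee_t-2\min_{[s,t]}\ee .$$
The Brownian continuum random tree \cite{Aldous} is the quotient $\TT_\ee$ of
$[0,1]$ by $\{d_\ee=0\}$. It carries the image $\mathbf m_\ee$ of Lebesgue
measure and is pointed at the class $o_\ee$ of $0$. Pointing it instead at a
sample from $\mathbf m_\ee$ does not change its law.

The cluster has three natural metrics: its own graph distance $d_K$ (the chemical
distance), its effective resistance $R_K$, and the restriction of $d_G$. The
last two are bounded by the first. Let $K_n$ be $K$ conditioned on $|K|=n$, and
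let $\mathbf m_n$ be the uniform probability measure on its vertices.

\begin{thm}\label{thm:crt}
For each $D\in\{d_K,R_K,d_G\}$ there is $c_D\in(0,\infty)$ such that
$$\Bigl(K_n,\frac{D}{\sqrt n},\mathbf m_n,o\Bigr)
\overset{(d)}{\underset{n\to\infty}{\longrightarrow}}
(\TT_\ee,c_D\,d_\ee,\mathbf m_\ee,o_\ee)$$
in the pointed Gromov--Hausdorff--Prokhorov topology. The three convergences
hold jointly, with the same excursion $\ee$.
\end{thm}

No assumption is made on the generating set, and there is no small parameter.
In Section~\ref{sec:arm} we deduce that $K$ reaches $D$-distance $r$ from the
origin with probability asymptotic to $\sqrt{2\pi}\,Ac_D/r$.

\subsection{Motivation, methods and open questions}

Until now, mean-field behaviour on these graphs was understood up to constant
factors. The triangle condition gives $\P(|K|\ge n)\asymp n^{-1/2}$ \cite{BA}
and a chemical one-arm probability of order $1/r$ \cite{KN}. A stronger $\ell^2$
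condition gives the same order for the word metric \cite{HutchL2}. Hutchcroft
\cite{HutchHyp} verified these conditions on hyperbolic graphs, and Choi and Seo
\cite{ChoiSeo} on acylindrically hyperbolic groups. A recent preprint
\cite{OpenAI} establishes them on all nonamenable quasi-transitive graphs. These
results give neither pointwise estimates on the law of $|K|$ nor a scaling
limit.

Finer information is available in two other settings. On free products and
other tree-like graphs, finite cutsets turn the cluster into a branching process
\cite{Kozakova,Spakulova}. On $\Z^d$ in sufficiently high dimension, Hara and
Slade \cite{HS} obtained the analogue of Theorem~\ref{thm:size} by the lace
expansion, and Blanc-Renaudie and Hutchcroft recently obtained the scaling limit
(see the account in \cite{Cabezas}). To our knowledge, neither
Theorem~\ref{thm:size} nor Theorem~\ref{thm:crt} was known for any one-ended
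nonamenable group, even a surface group.

Our plan comes from the work of Chen and Miermont \cite{CM} on long Brownian
bridges in hyperbolic space, which in turn draws on Le Gall \cite{LG}. They show
that distances \emph{from the root} determine the whole limiting metric, provided
that the law is invariant under re-rooting and that a one-sided bound of tree
type holds. We apply this principle in Sections~\ref{sec:tight} and
\ref{sec:conv}. It matters most for the word metric. When $G$ is not hyperbolic,
its geodesics have no reason to follow the branches of the cluster, and
re-rooting supplies the missing lower bound.

In \cite{CM}, the behaviour of distances from the root is a known theorem, based
on explicit heat kernels. Here it has to be proved, and hyperbolicity and
re-rooting turn out to be enough for this too:
\begin{itemize}
\item We cut the cluster at certain long isolated paths. The resulting blocks
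form a Galton--Watson tree, which is at most critical because clusters are
finite.
\item A finite subset of $\Gamma$ has many places where such a path can be
grafted. By re-rooting at these places, the number of children of a block is
comparable to its size. Hence blocks have finite mean size.
\item Theorem~\ref{thm:AB} then forces the tree to be critical with finite
variance.
\end{itemize}
In particular, the triangle condition is never used.

Several ingredients have close precedents. Cutting clusters into irreducible
pieces is the basis of Ornstein--Zernike theory \cite{CI}, and
Lemma~\ref{lem:pattern} is a pattern theorem in the manner of Kesten
\cite{Kesten}. Lemma~\ref{lem:free} is a variant of the supporting hyperplane
theorems of \cite{HutchHyp,ChoiSeo}, which descend from a lemma of Benjamini and
Schramm \cite{BS}. We give a short proof based on the farthest-point ordering of
\cite{Gonzalez}. Bounding distances by a {\L}ukasiewicz path and its mirror image
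is a device from the study of looptrees, see \cite{KR}.

Two questions remain open. We do not treat nonamenable groups such as
$F_2\times\Z$ or $\mathrm{SL}_3(\Z)$, for which our geometric construction is
not available. Also, we only prove that blocks have a finite second moment.
Exponential moments should give access to the near-critical regime.

Sections~\ref{sec:hyp} and \ref{sec:blocks} are deterministic.
Theorem~\ref{thm:size} is proved in Section~\ref{sec:reroot}, and
Theorem~\ref{thm:crt} in Section~\ref{sec:conv}. The letters $C$ and $\gamma$
denote large and small positive constants, which may change from line to line.

\section{Hyperbolicity}\label{sec:hyp}

By \cite[Theorems 1.1 and 1.2]{Osin}, $\Gamma$ has a generating set, possibly
infinite, whose word metric $d$ has the following properties.
\begin{itemize}
\item It is Gromov-hyperbolic.
\item It is acylindrical: for every $a$ there are integers $\Lambda_0,N_0$ such
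that, if $d(x,y)\ge\Lambda_0$, at most $N_0$ elements of $\Gamma$ move both $x$
and $y$ by at most $a$.
\item There are infinitely many loxodromic elements with pairwise disjoint sets
of fixed points at infinity.
\end{itemize}
Adding $S$ to the generating set preserves these properties, so we assume that
$d\le d_G$. If $\Gamma$ is hyperbolic, one can take $d=d_G$. We refer to
\cite[Chapter III.H]{BH} for the standard facts below.

Write $(x|y)_u=\frac12(d(u,x)+d(u,y)-d(x,y))$, $(x|y)=(x|y)_o$ and
$\|x\|=d(o,x)$. Gromov products are $1$-Lipschitz in each variable. There is an
integer $\delta\ge1$ such that
$(x|x')_u\ge\min\{(x|y)_u,(y|x')_u\}-\delta$ for all points. In particular,
\begin{equation}\label{eq:hyp}
(x|y)_u\le a\ \text{ and }\ (y|x')_u>a+\delta
\quad\Longrightarrow\quad (x|x')_u\le a+\delta .
\end{equation}
Also, if $t\le(x|y)_u$, the vertices at distance $t$ from $u$ on geodesics
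$[u,x]$ and $[u,y]$ are within $4\delta$ of each other. We will change base
points by the identity
\begin{equation}\label{eq:base}
(x|y)_u=d(u,g)+(x|y)_g-(u|x)_g-(u|y)_g .
\end{equation}

Define the \emph{overlap} of two segments by
$$\ov(x,y;x',y')=(y'|y)_x-(x'|y)_x=(y'|y)-(y'|x)-(x'|y)+(x'|x).$$
Acylindricity is used only through the next lemma.

\begin{lmm}\label{lem:overlap}
There are an integer $\Lambda$ and finite numbers $N(s)$ such that, whenever
$d(x,y)\le s$ and $d(x',y')\le s$, at most $N(s)$ elements $g$ satisfy
$\ov(gx,gy;x',y')\ge\Lambda$.
\end{lmm}

\begin{proof}
Take $\Lambda_0,N_0$ for $a=16\delta$, and put $\Lambda=\Lambda_0+\delta+2$. Fix
geodesics $[x,y]$ and $[x',y']$, and let $g$ be as in the statement. By
\eqref{eq:hyp}, $(x'|y')_{gx}\le(x'|gy)_{gx}+\delta$. So a vertex of $g[x,y]$
whose distance to $gx$ lies between $(x'|gy)_{gx}+\delta$ and $(y'|gy)_{gx}$ is
within $4\delta$ of a vertex of $[gx,y']$, which is itself within $4\delta$ of
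$[x',y']$. Thus $g$ sends two vertices of $[x,y]$ at distance $\Lambda_0$ to
within $8\delta$ of two vertices of $[x',y']$. Each choice of these four
vertices allows at most $N_0$ elements $g$.
\end{proof}

We now build the path along which clusters will be cut. Let $f$ be a loxodromic
element for which $m_0=d_G(o,f)$ is minimal. The translates by powers of $f$ of a
$d_G$-geodesic from $o$ to $f$ form a path $r=(r_i)_{i\in\Z}$ in $G$, with
$r_0=o$ and $r_{i+m_0}=fr_i$. This path is self-avoiding. Otherwise
$r_i=f^nr_j$ for some $0\le i,j<m_0$ and $n\neq0$, and the loxodromic element
$r_j^{-1}f^nr_j=r_j^{-1}r_i$ would be shorter than $f$.

Let $b$ be a loxodromic element with no fixed point at infinity in common with
$f$. Consider the walk that follows $(r_i)_{i\le0}$, then a path from $o$ to $b$,
then $(br_{-i})_{i\ge0}$. Its two ends converge to different boundary points, so
it is a quasi-geodesic for $d$ and has finitely many self-intersections. Let
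$\beta$ be its loop-erasure. The three rays $(b^ir_j)_{j\ge0}$, $i=0,1,2$, also
have different endpoints. By stability of quasi-geodesics, we can fix an integer
$\tau\ge\delta+\Lambda$ such that
\begin{itemize}
\item[(a)] $(x|x')_y\le\tau$ whenever $x,y,x'$ occur in this order on $r$ or on
$\beta$;
\item[(b)] $\|b^i\|\le\tau$ and $(b^ir_j|b^{i'}r_{j'})\le\tau$ for distinct
$i,i'\in\{0,1,2\}$ and all $j,j'\ge0$.
\end{itemize}

Put $\theta=100\tau$, and fix $L\ge1$ such that $z=f^L$ satisfies
$\|z\|\ge10\theta$. The \emph{arm} is the path $\alpha=(r_0,\dots,r_{Lm_0})$ from
$o$ to $z$. Let $c=f^Mbf^{-M}$, and let $\pi$ be the portion of $f^M\beta$ from
$o$ to $c$. We fix $M$ so large that $\|c\|\ge2\|z\|$,$$\pi\text{ begins with }\alpha\text{ and ends with }c\alpha\text{ run backwards},$$
and these two arms are disjoint. Thus $\pi$ looks the same from its two ends.
The part of $\pi$ from $z$ to $cz$ is the \emph{link}, and $\ell$ denotes its
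number of inner vertices. Note that $c^2\ne o$.

For $g,v\in\Gamma$ set $\phi_g(v)=(v|gz)_g$. This measures how far $v$ lies in
the direction of the arm $g\alpha$. We say that $g$ is \emph{free} for a set $B$
if $\phi_g\le\theta$ on $B$.

\begin{lmm}\label{lem:free}
There is $R$ such that, for every finite $B\subset\Gamma$, at least $|B|$
elements within $d_G$-distance $R$ of $B$ are free for $B$.
\end{lmm}

\begin{proof}
Call $g$ blocked if none of $g,gb,gb^2$ is free. We show that at most
$3N(\|z\|)|B|$ elements are blocked. This is enough: by nonamenability, a
$d_G$-neighbourhood of $B$ of bounded radius has at least $(3N(\|z\|)+3)|B|$
elements, and each free element comes from at most three unblocked ones.

Order $B$ as follows. Choose $a_1$ arbitrarily and set $h(a_1)=-\infty$. Then
choose $a_j$ among the remaining points $a$ so as to minimize
$\max_{i<j}(a|a_i)$, and call this minimum $h(a_j)$. We claim that
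\begin{equation}\label{eq:net}
u\in B,\ \|u\|>t\quad\Longrightarrow\quad
\exists\,u'\in B:\ h(u')\le t,\ (u|u')>t .
\end{equation}
If $h(u)\le t$, take $u'=u$. Otherwise let $j$ be the first index with
$h(a_j)>t$. Then $u$ was still a candidate at step $j$, so $(u|a_i)>t$ for some
$i<j$.

Let $g$ be blocked, and put $s=\|g\|$, $g_i=gb^i$ and $z_i=g_iz$. There are
$u_i\in B$ with $\phi_{g_i}(u_i)>\theta$, hence $(u_i|z_i)_g>99\tau$. By (b), at
least two indices $i,i'$ satisfy $(o|z_i)_g\le2\tau$. For these indices,
$(o|u_i)_g\le3\tau$ by \eqref{eq:hyp}, and \eqref{eq:base} gives
$$(u_i|z_i)>s+94\tau,\qquad s-4\tau\le(z_i|z_{i'})\le s+\tau,\qquad
(g_i|z_i)\ge s-3\tau .$$
Apply \eqref{eq:net} to $u_i$ and $u_{i'}$ with $t=s+50\tau$. The resulting
points satisfy $(u'_i|z_i)\ge s+49\tau$, and likewise for $i'$. They are
therefore distinct, and $(u'_i|u'_{i'})\ge s-6\tau$. Say that $a=u'_i$ is the
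later of the two in our ordering. Then
$$s-6\tau\le h(a)\le s+50\tau,\qquad \|a\|>s+50\tau .$$

On a fixed geodesic $[o,a]$, let $x_a$ and $y_a$ be the vertices at distances
$\max(0,\lfloor h(a)\rfloor-\theta)$ and $\min(\|a\|,\lfloor h(a)\rfloor+\theta)$
from $o$. They depend only on $a$, and $d(x_a,y_a)\le\|z\|$. Since
$\|x_a\|\le s$ and $\|y_a\|\ge s+50\tau$, we have
$$(y_a|z_i)\ge s+48\tau,\qquad (y_a|g_i)\le s+\tau,\qquad
(x_a|g_i)\ge(x_a|z_i)-4\tau .$$
Hence $\ov(g_i,g_iz;x_a,y_a)\ge43\tau\ge\Lambda$. By Lemma~\ref{lem:overlap},
each $a\in B$ accounts for at most $N(\|z\|)$ elements $g_i$.
\end{proof}

\section{Cutting and grafting}\label{sec:blocks}

Give the vertices of $G$ independent \emph{marks}, independent of the
percolation, equal to $0,1,2$ with probabilities $1-2\eps,\eps,\eps$. The value
of $\eps$ is fixed after Lemma~\ref{lem:graft}. A \emph{figure} is a finite
connected subgraph $B$ of $G$ with marked vertices. Its weight $w(B)$ is the
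probability that it is the marked cluster of a given one of its vertices. Suppose
that $B$ has $|B|$ vertices, $e(B)$ edges, and $\chi(B)$ \emph{chords}, that is,
edges of $G$ outside $B$ with both ends in $B$. Then
\begin{equation}\label{eq:weight}
w(B)=p^{e(B)}(1-p)^{|S||B|-2e(B)-\chi(B)}\prod_{v\in B}\P(\text{mark of }v).
\end{equation}

A vertex $g$ with mark $2$ is a \emph{port} of $B$ if $g\alpha\subset B$ and the
other vertices of $g\alpha$ have mark $1$ and meet no edge of $B$ outside
$g\alpha$. A \emph{block} is a figure $B$ together with a set $P$ of ports such
that, for all $g\in P$ and $v\in B\setminus g\alpha$,
\begin{equation}\label{eq:block}
\phi_g(v)\le\theta\ \text{ if $v$ has mark }0,\qquad
\phi_g(v)\le2\theta\ \text{ otherwise}.
\end{equation}
The slack in the second case will leave room for grafting. From now on, the
ports of a block are the elements of $P$. Every figure is a block with
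$P=\emptyset$.

A \emph{neck} of $B$ is a translate $g\pi\subset B$ whose two ends have mark
$2$, whose inner vertices have mark $1$ and degree $2$ in $B$, and whose edges
are cut edges of $B$. A neck is determined by any of its inner vertices, and a
neck with an end at $g$ contains $g\alpha$. So distinct necks are
vertex-disjoint. For the same reasons, the arms of distinct ports are disjoint
from one another and from all necks. Since $c^2\ne o$, a neck determines $g$.

To \emph{cut} a neck is to delete the edges and inner vertices of its link, and
to declare its two ends to be ports. A set of necks of a block is
\emph{admissible} if all the pieces obtained by cutting it are blocks. A block
is \emph{irreducible} if it has no nonempty admissible set.

\begin{lmm}\label{lem:unique}
Every block has exactly one admissible set whose pieces are all irreducible.
\end{lmm}

\begin{proof}
Condition \eqref{eq:block} for a given port is inherited by smaller pieces. So a
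union of admissible sets is admissible, and there is a largest admissible set.
If $\mathcal N$ is admissible, the admissible sets containing $\mathcal N$ are
exactly those obtained by adding an admissible set of each piece. Hence the
pieces of $\mathcal N$ are irreducible if and only if $\mathcal N$ is the
largest admissible set.
\end{proof}

Conversely, two ports $g,g'$ with $g'=gc^{\pm1}$ can be joined by a translate of
the link, with marks $1$. A \emph{tree of blocks} is a finite family of blocks
joined in this way along the edges of a tree, each port being used at most once.
We do not assume that the different parts are disjoint in $G$. The next lemma
shows that they always are. Put $\lambda=w(\pi)/w(\alpha)^2$, where $\pi$ and
$\alpha$ are marked as above.

\begin{lmm}\label{lem:glue}
In a tree of $k$ blocks $B_1,\dots,B_k$, two vertices that are not in a common
block or a common neck are at $d_G$-distance at least $2$. The union is a figure
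of weight $\lambda^{k-1}\prod_iw(B_i)$. Moreover, if $x_0$ is a port of one
block, and a path in the tree leaves this block by another port and enters
successive blocks at the ports $x_1,\dots,x_h$, then $d_G(x_0,x_h)\ge h$.
\end{lmm}

\begin{proof}
Let $g$ be a port joined to $g'$. Let $V(g)$ consist of the vertices of the block
of $g$ outside $g\alpha$, and of everything attached through its other ports.
Let $V^*(g)$ consist of $V(g')$, the arm $g'\alpha$ and the inner vertices of the
link. We claim that
\begin{equation}\label{eq:sep}
\phi_g\le2\theta+\delta\ \text{ on }V(g),\qquad \phi_g\ge9\theta\ \text{ on }V^*(g).
\end{equation}

We first check that the upper bound for $g'$ implies the lower bound for $g$. If
$v$ lies on the neck beyond $gz$, then $\phi_g(v)\ge\|z\|-\tau$ by (a). This
applies to $v=g'$, and symmetrically $\phi_{g'}(g)\ge\|z\|-\tau$. If
$v\in V(g')$, then \eqref{eq:hyp} gives $(v|g)_{g'}\le3\theta$, so
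$(v|g')_g\ge\|c\|-3\theta\ge\|z\|$. Hence
$\phi_g(v)\ge\|z\|-\tau-\delta\ge9\theta$.

We now prove the upper bound by induction on the number of blocks that meet
$V(g)$. In the block of $g$ it follows from \eqref{eq:block}. Otherwise
$v\in V^*(g_1)$ for another port $g_1$ of that block, and $\phi_{g_1}(v)\ge9\theta$
by induction and the previous paragraph. Since $\phi_{g_1}(g)\le2\theta$,
\eqref{eq:hyp} gives $(g|v)_{g_1}\le2\theta+\delta$. Then \eqref{eq:base} gives
$(v|g_1z)_g>4\theta$. As $(g_1z|gz)_g\le2\theta$, a last application of
\eqref{eq:hyp} gives $\phi_g(v)\le2\theta+\delta$.

If two vertices are not in a common block or neck, then for some $g$ one of them
lies in $V(g)$ and the other in $V^*(g)$. Since $\phi_g$ is $1$-Lipschitz, the
first assertion follows from \eqref{eq:sep}. Thus every vertex, edge and chord of
the union belongs to a block or a neck, and those that belong to both are those
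of the arms. The formula for the weight now follows from \eqref{eq:weight}.

Finally, let $g$ be the port joined to $x_1$. By \eqref{eq:sep} and
\eqref{eq:hyp}, both $(x_0|x_h)_g$ and $(g|x_h)_{x_1}$ are at most $3\theta$.
Hence
$$d(x_0,x_h)\ge d(g,x_h)-3\theta\ge\|c\|+d(x_1,x_h)-9\theta\ge d(x_1,x_h)+1,$$
and we conclude by induction.
\end{proof}

By Lemmas~\ref{lem:unique} and \ref{lem:glue}, figures are in bijection with
trees of irreducible blocks in which every port is used. In later sections, the
necks of a cluster are those of this decomposition.

\begin{lmm}\label{lem:graft}
There are $\rho<\infty$ and $\eps_0\in(0,1)$, not depending on $\eps$, with the
following property. Let $(B,P)$ be a block. Assume that $P=\emptyset$, or that at
most $\eps_0|B|$ vertices have a nonzero mark. Then at least $|B|/2$ elements
$g\notin B$ are \emph{available}, in the following sense: one can obtain a block
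$(B',P\cup\{g\})$ by attaching to $B$ a path of length at most $\rho$ that meets
$B$ only at its first vertex, ends with $g\alpha$, and has mark $1$ at every new
vertex other than $g$. If $B$ is irreducible, so is any such $B'$.
\end{lmm}

\begin{proof}
Fix $m\ge L$ with $\|f^m\|\ge R+2\theta$, and put $\rho=R+(m+L)m_0$. Let $x$ be
one of the free elements given by Lemma~\ref{lem:free}, and let $a\in B$ satisfy
$d_G(a,x)\le R$. Put $g=xf^m$. Walk from $a$ to $x$ along a $d_G$-geodesic, and
then along $xr$ up to $gz$.

If $v\in B$, then $(v|g)_x\le\theta+\delta$, by freeness, (a) and
\eqref{eq:hyp}. If $v$ is on the geodesic, then $(v|g)_x\le R$. In both cases
$(v|x)_g>2\tau$. By (a), this shows that $v\notin g\alpha$, and by
\eqref{eq:hyp} that $\phi_g(v)\le2\tau$. The vertices of $xr$ before $g$ are also
outside $g\alpha$, and satisfy $\phi_g\le\tau$. Keep the walk after its last
visit to $B$, and erase its loops. We obtain a path of the required form, and
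\eqref{eq:block} holds for the new port $g$.

If $P\neq\emptyset$, we must also respect the old ports. Discard $x$ if the
$d_G$-ball of radius $\rho$ around $x$ contains a vertex of $B$ with a nonzero
mark, or if $\phi_{g_0}$ varies by at least $\Lambda$ on this ball for some
$g_0\in P$. For $u,u'$ in the ball of radius $\rho$ around $o$,
$$\phi_{g_0}(xu')-\phi_{g_0}(xu)=\ov(x^{-1}g_0,x^{-1}g_0z;u,u').$$
So by Lemma~\ref{lem:overlap} each port discards a bounded number of elements.
For small $\eps_0$, at most $|B|/2$ elements are discarded in all. If $x$ is
kept, then $a$ and the attachment point have mark $0$. The old ports therefore
remain ports, and every new vertex satisfies
$\phi_{g_0}\le\phi_{g_0}(a)+\Lambda\le2\theta$.

Finally, a neck of $B'$ avoids $g\alpha$, so its ends lie in $B$ and it is a neck
of $B$. An admissible set of $B'$ is thus admissible in $B$, where the pieces are
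smaller.
\end{proof}

We fix $\eps=\eps_0/8$. Observe that in Lemma~\ref{lem:graft},
\begin{equation}\label{eq:cost}
w(B)\le Cw(B'),\quad\text{and each pair $(B',g)$ comes from at most $\rho$ blocks }B.
\end{equation}

\section{Invariance under re-rooting}\label{sec:reroot}

For a nonnegative translation-invariant function $F$ of a block, write
$\langle F\rangle=\sum_{B\ni o}F(B)/|B|$. The next identity is a form of the
mass-transport principle. It lets us move the root from a vertex to a port, a
neck, or an available element.

\begin{lmm}\label{lem:reroot}
If $F(B,g)\ge0$ is invariant under simultaneous translation of $B$ and $g$, then
$$\Bigl\langle\sum_{g\in\Gamma}F(\cdot,g)\Bigr\rangle=\sum_BF(B,o).$$
In particular, given $K$ up to translation, the origin is a uniform vertex of $K$.
\end{lmm}

\begin{proof}
Translating by $g^{-1}$ turns the left side into
$\sum_g\sum_{B\ni g^{-1}}F(B,o)/|B|$.
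\end{proof}

\subsection{The tree of blocks}

A \emph{planted tree} is a tree of irreducible blocks with exactly one unused
port, located at $o$. Let $Z$ be the total weight of planted trees. The block
$\alpha$ shows that $Z>0$. Joining one planted tree to the translate by $c$ of
another produces each cluster having $\pi$ as a neck exactly once. Hence
$\lambda Z^2\le1$, and $Z$ is finite.

Put $q=2\lambda Z$. Each port can be joined in two ways, so decomposing at the
first block shows that
$$Q(B,P)=Z^{-1}w(B)\,q^{|P|-1}$$
is a probability distribution on irreducible blocks with $o\in P$. Under $Q$, let
$$\xi=|P|-1,\qquad \eta=|B|+\ell .$$
Consider the branching process in which blocks are independent with law $Q$, and
each port $g$ other than the entry port receives a new block, translated to $gc$
or $gc^{-1}$ by a fair coin toss. It produces a given planted tree with
probability equal to its weight divided by $Z$. These probabilities add up to
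$1$, so the process is almost surely finite. Therefore
\begin{equation}\label{eq:sub}
\E[\xi]\le1 .
\end{equation}
We write $Y$ for the sum of $\eta$ over all blocks of the process.

\begin{lmm}\label{lem:pattern}
There is $C_0$ such that $\zeta=(\eta-C_0(\xi+1))^+$ has an exponential moment.
Moreover, $\P(|K|=n,\ K\text{ has no neck})\le Ce^{-\gamma n}$.
\end{lmm}

\begin{proof}
For a translation-invariant family $\FF$ of blocks, put
$m(\FF)=\langle w\,q^{|P|}\mathbf 1_\FF\rangle$. Let $j=\lfloor\gamma_0n\rfloor$,
with $\gamma_0$ small. We show that the irreducible blocks with $n$ vertices and
at most $j$ ports have $m$-measure at most $Ce^{-\gamma n}$.

Those with more than $\eps_0n/2$ nonzero marks contribute at most
$$\P\bigl(\mathrm{Bin}(n,\eps_0/4)>\eps_0n/2\bigr)\sum_{i\le j}\binom niq^i,$$
which is exponentially small if $\gamma_0$ is small enough. Let $\FF_0$ be the
family of the others, and let $\FF_{i+1}$ consist of all blocks obtained from
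$\FF_i$ by one graft. For $i\le j$, the blocks of $\FF_i$ are irreducible. They
have at least $n$ vertices, at most $2j$ ports, and at most
$\eps_0n/2+\rho j\le\eps_0n$ nonzero marks. Re-root at an available element,
graft, and re-root back from the new port. By Lemmas~\ref{lem:graft} and
\ref{lem:reroot} and by \eqref{eq:cost}, for $i<j$,
$$\frac n2\,m(\FF_i)\le\sum_{\substack{B\in\FF_i\\ o\text{ available}}}w(B)q^{|P|}
\le C\sum_{\substack{B'\in\FF_{i+1}\\ o\in P'}}w(B')q^{|P'|}
\le2jC\,m(\FF_{i+1}).$$
For small $\gamma_0$ this gives $m(\FF_0)\le2^{-j}m(\FF_j)$. If $j\ge1$, every
block of $\FF_j$ has a port, so $m(\FF_j)\le qZ$ by Lemma~\ref{lem:reroot}. This
proves the claim.

The blocks without ports give the second assertion. By Lemma~\ref{lem:reroot}
again, $Q(|B|=n,\ \xi+1\le\gamma_0n)\le Cne^{-\gamma n}$. This gives the first
assertion, with $C_0=\ell+1/\gamma_0$.
\end{proof}

\begin{prp}\label{prp:crit}
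We have $\E[\xi]=1$, $\sigma^2:=\mathrm{Var}(\xi)\in(0,\infty)$ and
$\E[\eta^2]<\infty$. The differences of points in the support of $(\xi,\eta)$
generate $\Z^2$.
\end{prp}

\begin{proof}
By \eqref{eq:sub} and Lemma~\ref{lem:pattern}, $\mu:=\E[\eta]$ is finite. Next,
apply Lemma~\ref{lem:graft} to whole clusters, for which $P=\emptyset$. By
Lemma~\ref{lem:reroot} and \eqref{eq:cost},
$$\P(|K|\ge n)\le2\sum_{\substack{|B|\ge n,\ P=\emptyset\\ o\text{ available}}}w(B)
\le C\sum_{\substack{|B'|\ge n\\ P'=\{o\}}}w(B')\le CZ\,\P(Y\ge n).$$
Here the sums include reducible blocks, and the last step uses
Lemma~\ref{lem:unique} to view $B'$ as a planted tree. So
Theorem~\ref{thm:AB} shows that $u=1-\E[e^{-hY}]$ satisfies $h\le Cu^2$ for
$0<h\le1$.

The branching property gives
$1-u=\E[e^{-h\eta}(1-u)^\xi]\ge\E[(1-u)^\xi]-h\mu$. Rearranging,
$$(1-\E[\xi])\,u+\E\bigl[(1-u)^\xi-1+\xi u\bigr]\le h\mu\le C\mu u^2 .$$
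Both terms on the left are nonnegative, and $u\to0$ as $h\to0$. Dividing by $u^2$
and using Fatou's lemma, we get $\E[\xi]=1$ and $\E[\xi(\xi-1)]<\infty$.
Lemma~\ref{lem:pattern} then gives $\E[\eta^2]<\infty$.

For each $i\ge0$, extend $\alpha$ by the vertices $r_{-1},\dots,r_{-i}$, with
mark $0$. By (a), this is an irreducible block with $\xi=0$. So $\sigma>0$, and
$(0,1)$ is a difference of points in the support. For large $i$,
Lemma~\ref{lem:graft} applies to this block and produces one with $\xi=1$.
\end{proof}

\subsection{The size of the cluster}

For $a\in\{1,2\}$, let $Y_a$ be the sum of $a$ independent copies of $Y$, and let
$k$ be the total number of blocks in the corresponding trees. If
$(\xi_i,\eta_i)$ are independent copies of $(\xi,\eta)$, the cycle lemma gives
\begin{equation}\label{eq:cycle}
\P(k=j,\ Y_a=n)=\frac aj\,
\P\Bigl(\sum_{i=1}^j\xi_i=j-a,\ \sum_{i=1}^j\eta_i=n\Bigr).
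\end{equation}
Let $\psi$ be the centred Gaussian density with the covariance of $(\xi,\eta)$.
By Proposition~\ref{prp:crit} we can apply the local limit theorem in the form
\cite[Theorem 22.1]{BR}. It states that, uniformly over the $v$ for which
$j(1,\mu)+\sqrt j\,v\in\Z^2$,
\begin{equation}\label{eq:llt}
\P\Bigl(\sum_{i=1}^j(\xi_i,\eta_i)=j(1,\mu)+\sqrt j\,v\Bigr)
=\frac1j\Bigl(\psi(v)+\frac{o(1)}{1+|v|^2}\Bigr).
\end{equation}

The event on the right of \eqref{eq:cycle} forces $j\le n$ and
$\sum_{i\le j}\zeta_i\ge n-2C_0j$. By Lemma~\ref{lem:pattern}, for small
$\gamma_1>0$ the values $j<\gamma_1n$ therefore contribute $O(e^{-\gamma n})$. For
the other values we use \eqref{eq:llt}, with $v=(-a,n-\mu j)/\sqrt j$. The sum
over $j$ is a Riemann sum, and $\int\psi(0,t)\,dt=1/(\sigma\sqrt{2\pi})$. Hence
\begin{equation}\label{eq:Y}
\P(Y_a=n)\sim\frac{a\sqrt\mu}{\sigma\sqrt{2\pi}}\;n^{-3/2}.
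\end{equation}
The same computation shows that $(k-n/\mu)/\sqrt n$ is tight given $Y_a=n$.

\begin{proof}[Proof of Theorem \ref{thm:size}]
Join two independent planted trees along $\pi$. The result is a cluster $K^*$
with $k-1$ necks and $Y_2-\ell$ vertices. Let $F$ be a bounded
translation-invariant function of a cluster. Re-rooting at a neck, and using
Lemma~\ref{lem:pattern} for clusters without necks, we obtain
\begin{equation}\label{eq:unroot}
\E[F(K);|K|=n]=\lambda Z^2\,\E\Bigl[\frac{n}{k-1}F(K^*);\,Y_2=n+\ell\Bigr]
+O(\|F\|_\infty e^{-\gamma n}).
\end{equation}
Given $Y_2=n+\ell$, the factor $n/(k-1)$ tends to $\mu$ in probability. It is at
most $n$, and it is bounded outside an event of exponentially small probability.
Taking $F=1$ proves the theorem, with
$A=2\lambda Z^2\mu^{3/2}/(\sigma\sqrt{2\pi})$.
\end{proof}

Let $K_n^*$ be $K^*$ conditioned on $Y_2=n+\ell$. Identity \eqref{eq:unroot} also
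shows that the laws of $K_n$ and $K_n^*$, considered up to translation, are at
total variation distance $o(1)$.

\section{Tightness estimate}\label{sec:tight}

In this section we consider one planted tree, and $\P_n$ denotes its law given
$Y=n$. We still write $d_K$ and $R_K$ for the metrics of the figure it defines.
Order the ports of each block by a fixed rule, and number the blocks
$0,\dots,k-1$ in depth-first order. Let $x_i$ be the entry port of block $i$, let
$H_i$ be its height in the tree, and put $W_i=\sum_{j<i}(\xi_j-1)$.

\begin{lmm}\label{lem:tree}
Under $\P_n$ we have, in probability,
$$\frac kn\to\frac1\mu,\qquad \frac{\max_i\eta_i}{\sqrt n}\to0,\qquad
\frac1n\max_{i\le k}\Bigl|\sum_{j<i}\eta_j-\mu i\Bigr|\to0 .$$
Moreover, $k^{-1/2}(H_{\lfloor(k-1)t\rfloor},W_{\lfloor kt\rfloor})_{0\le t\le1}$
converges in distribution to $(2\ee/\sigma,\sigma\ee)$, for the uniform topology.
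\end{lmm}

\begin{proof}
By tightness, we may condition on a value of $k$ with $|k-n/\mu|\le C\sqrt n$.
The sequence of blocks is then a cyclic shift of $k$ independent blocks
conditioned as on the right of \eqref{eq:cycle}. By \eqref{eq:llt}, each half of
this conditioned sequence has a bounded density with respect to an unconditioned
one. Since $\E[\eta^2]<\infty$, the first three assertions follow. For the same
reason, the empirical distribution of the $\xi_i$ converges to the law of $\xi$,
together with its second moment, and $\max_i\xi_i=o(\sqrt k)$.

Given this empirical distribution, the plane tree is uniform among those with the
same numbers of nodes of each degree. Broutin and Marckert \cite{BM} proved that,
under exactly these conditions on the degrees, the height process and the
{\L}ukasiewicz path of such a tree converge as stated.
\end{proof}

We will use the usual spinal decomposition. Let $\widehat Q$ be the law of a
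block with a distinguished port $g\ne o$, in which each pair $(B,g)$ has
probability $Q(B)$. This is a probability because $\E[\xi]=1$. A \emph{spine} of
length $h$ consists of $h$ independent such blocks, each joined to the next at
its distinguished port by a fair coin toss. In the unconditioned tree, the
expected number of blocks of height $h$ whose line of ancestors has a given
property is the probability that the spine has this property. Given the line of
ancestors, the rest consists of $1+\sum_{j=1}^h(\widehat\xi_j-1)$ independent
planted trees. Here hats denote variables under $\widehat Q$.

\begin{lmm}\label{lem:tight}
For every $a>0$,
$$\lim_{s\to0}\limsup_{n\to\infty}
\P_n\Bigl(\max_{|i-j|\le sk}d_K(x_i,x_j)>a\sqrt n\Bigr)=0 .$$
\end{lmm}

\begin{proof}
The distance $d_K(x_i,x_j)$ is at most the sum of $\eta_u$ over the blocks $u$ on
the path from $i$ to $j$ in the tree, and $\eta_u\le C_0(\xi_u+1)+\zeta_u$.

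We first control the terms $\zeta_u$. By the Cauchy--Schwarz inequality,
$\widehat\zeta$ has an exponential moment. So for large $C$,
$$n\sum_{h\ge1}\P\bigl(\widehat\zeta_1+\dots+\widehat\zeta_h>C(h+\log n)\bigr)=O(n^{-2}).$$
Consider pairs made of a block $u$ among the first $n$ and a descendant $v$ of
$u$. The left side bounds the expected number of such pairs for which the sum of
$\zeta$ from $u$ to the parent of $v$ exceeds $C(H_v-H_u+\log n)$. By
\eqref{eq:Y}, with $\P_n$-probability tending to $1$ there is no such pair.

Let $F_i$ be the sum of $\xi_u+1$ over the strict ancestors $u$ of $i$. If $i<j$
have last common ancestor $i\wedge j$, then
$\min_{[i,j]}F\le F_{i\wedge j}+\max_u\xi_u+1$. So, with high probability, for
all $i<j$,
\begin{equation}\label{eq:oneside}
d_K(x_i,x_j)\le C\Bigl(F_i+F_j-2\min_{[i,j]}F\Bigr)+C\Bigl(\log n+\max_u\eta_u\Bigr).
\end{equation}

It remains to control the oscillations of $F$. The ancestors of $i$ have $W_i$
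children to the right of the ancestral line, and $\widetilde W_{k-i+H_i}+1$
children to its left, where $\widetilde W$ is the {\L}ukasiewicz path of the
mirror image of the tree. Hence
$$F_i=W_i+\widetilde W_{k-i+H_i}+1+2H_i .$$
The path $\widetilde W$ has the same law as $W$, and $\max H=o(k)$. By
Lemma~\ref{lem:tree}, each term is asymptotically equicontinuous after rescaling
time by $k$ and space by $\sqrt n$. The result follows from \eqref{eq:oneside}.
\end{proof}

\section{Convergence}\label{sec:conv}

Fix $D\in\{d_K,R_K,d_G\}$. We begin with distances from the root.

\begin{lmm}\label{lem:radial}
There is $\kappa_D\in(0,\infty)$ such that, if $U$ is a uniformly chosen block,
then $n^{-1/2}(D(x_0,x_U)-\kappa_DH_U)\to0$ in probability under $\P_n$.
\end{lmm}

\begin{proof}
Let $\widehat x_0=o,\widehat x_1,\dots$ be the entry ports along the spine. The
increments $\widehat x_j^{-1}\widehat x_{j+1}$ are independent and identically
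distributed. The variables $D(\widehat x_j,\widehat x_{j+1})$ are bounded by a
constant times the size of the block, so they are integrable, since
$\E[\widehat\eta]=\E[\xi\eta]<\infty$.

The ports $\widehat x_j$ are cut vertices. So for $D=d_K$ or $R_K$, the distance
$D(\widehat x_0,\widehat x_h)$ is a sum of $h$ independent, identically
distributed positive variables. For $D=d_G$, it is the distance travelled by a
random walk on $\Gamma$. This is subadditive, and at least $h$ by
Lemma~\ref{lem:glue}. By the law of large numbers or Kingman's theorem,
$D(\widehat x_0,\widehat x_h)/h$ converges to a constant
$\kappa_D\in(0,\infty)$.

Fix $a\in(0,1)$. Call a block $i$ bad if $a\sqrt n\le H_i\le\sqrt n/a$ and
$|D(x_0,x_i)-\kappa_DH_i|>a^2H_i$. By Lemma~\ref{lem:tree}, $H_U/\sqrt n$
converges in law to a positive variable, and $k\sim n/\mu$. It is therefore
enough to show that the expected number of bad blocks under $\P_n$ is $o(n)$.

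By \eqref{eq:Y} and the local limit theorem for stable laws \cite[\S50]{GK}, a
sum of $j$ independent copies of $Y$ takes any given value with probability at
most $C/j^2$. The variables $\widehat\xi-1$ are nonnegative with mean $\sigma^2$.
So at least $\sigma^2h/2$ trees hang from a spine of length $h$, except with
probability $e^{-\gamma h}$. The spinal decomposition then gives
$$\E\bigl[\#\{\text{bad blocks}\};\,Y=n\bigr]\le
\sum_{a\sqrt n\le h\le\sqrt n/a}\Bigl(\frac{C}{h^2}\,
\P\bigl(|D(\widehat x_0,\widehat x_h)-\kappa_Dh|>a^2h\bigr)+e^{-\gamma h}\Bigr).$$
The right side is $o(n^{-1/2})$. Dividing by $\P(Y=n)$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:crt}]
We may work with $K_n^*$, pointed at a uniform vertex. By \eqref{eq:Y}, for each
fixed $j$, the first of its two trees has mass $j$ with probability tending to
$\P(Y=j)/2$, and so does the second. These limits add up to $1$. Hence the mass
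of the smaller tree is tight, and given this mass $j$, the larger tree is a
translate of a tree with law $\P_{n+\ell-j}$. We apply the notation and results
of Section~\ref{sec:tight} to the larger tree.

For $s,t\in[0,1]$, let $D_n(s,t)$ be $n^{-1/2}$ times the $D$-distance between
the entry ports of blocks $\lfloor(k-1)s\rfloor$ and $\lfloor(k-1)t\rfloor$. Let
$T_n(s,t)$ be $n^{-1/2}$ times the distance between these blocks in the tree. By
Lemma~\ref{lem:tree},
\begin{equation}\label{eq:T}
T_n\overset{(d)}{\longrightarrow}\frac{2}{\sigma\sqrt\mu}\,d_\ee
\quad\text{uniformly on }[0,1]^2 .
\end{equation}

We now re-root. For two necks $g\pi$ and $g'\pi$ of a cluster, let
$\Delta(g\pi,g'\pi)$ be the difference between $D(g,g')$ and $\kappa_D$ times the
distance between the corresponding edges of the tree of blocks. The decomposition
into blocks does not depend on a root, so $\Delta$ is translation invariant. The
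law of $K_n^*$ is proportional to $w$ on the clusters of size $n$ having $\pi$ as
a neck. By Lemma~\ref{lem:reroot}, $\pi$ is therefore a uniform neck of this
cluster. If $V,V'$ are two independent uniform necks, it follows that
$$\Delta(V,V')\overset{(d)}{=}\Delta(\pi,V).$$

Apart from a tight number of them, the necks are those leading into the blocks of
the larger tree. So Lemma~\ref{lem:radial} shows that $\Delta(\pi,V)=o(\sqrt n)$
in probability, and the same holds for $\Delta(V,V')$. Thus, for independent
uniform $s,t\in[0,1]$,
\begin{equation}\label{eq:typ}
D_n(s,t)-\kappa_DT_n(s,t)\to0\quad\text{in probability.}
\end{equation}

Since $D\le d_K$, Lemma~\ref{lem:tight} and the triangle inequality show that
$D_n$ is asymptotically equicontinuous. So is $T_n$, by \eqref{eq:T}. If
$|D_n-\kappa_DT_n|$ were large at one point, it would then be large on a square
of fixed size, which \eqref{eq:typ} excludes. Hence
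$\sup|D_n-\kappa_DT_n|\to0$ in probability. With $c_D=2\kappa_D/(\sigma\sqrt\mu)$,
we obtain $D_n\to c_Dd_\ee$ uniformly in distribution, jointly for the three
metrics.

Finally, list the vertices of $K_n^*$ in depth-first order of the blocks of the
larger tree, counting each link with the block it leads to. Put the vertices of
the smaller tree first. This defines a map $v_n:[0,1]\to K_n^*$ that sends
Lebesgue measure to the uniform measure. By Lemma~\ref{lem:tree}, uniformly in
$t$, the vertex $v_n(t)$ is within distance $o(\sqrt n)$ of the entry port of a
block of index $kt+o(k)$. Therefore
$$\bigl(n^{-1/2}D(v_n(s),v_n(t))\bigr)_{s,t\in[0,1]}
\overset{(d)}{\longrightarrow}c_D\,d_\ee$$
uniformly. By Skorokhod's theorem we may assume that this holds almost surely.
Pairing $v_n(t)$ with the class of $t$ in $\TT_\ee$ gives a correspondence of
vanishing distortion, which supports a coupling of the two measures. Pointing
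both spaces at the images of an independent uniform $t$ completes the proof.
\end{proof}

\section{The one-arm probability}\label{sec:arm}

Let $\rad_D=\max_{v\in K}D(o,v)$. The following is the analogue of Kolmogorov's
estimate for the survival of a critical branching process.

\begin{thm}
For each $D\in\{d_K,R_K,d_G\}$,
$$\P(\rad_D\ge t)\sim\frac{\sqrt{2\pi}\,A\,c_D}{t}\qquad\text{as }t\to\infty .$$
\end{thm}

\begin{proof}
We first exclude small clusters, by the argument of Kozma and Nachmias
\cite{KN}. For integer $t$, let $\Phi(t)$ be the supremum, over all subgraphs of
$G$ and all starting vertices, of the probability that percolation with parameter
$p$ reaches chemical distance $t$. Suppose that a cluster reaches distance $3t$
and has at most $at^2$ vertices. Then some chemical sphere with radius between
$t$ and $2t$ is nonempty and has at most $at$ vertices. Explore the cluster up to
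the first such sphere. One of its vertices must reach distance $t$ in the
unexplored subgraph. So, in any subgraph,
\begin{equation}\label{eq:KN}
\P(\rad_{d_K}\ge3t,\ |K|\le at^2)\le at\,\Phi(t)^2 .
\end{equation}
With Theorem~\ref{thm:size} this gives
$\Phi(3t)\le at\,\Phi(t)^2+C/(t\sqrt a)$. Taking $a=C_1^{-4/3}$ with $C_1$ large,
induction gives $\Phi(3^j)\le C_13^{-j}$. Thus $\Phi(t)\le C/t$. Since
$D\le d_K$, \eqref{eq:KN} now shows that
$\P(\rad_D\ge t,\ |K|\le at^2)\le Ca/t$ for large $t$.

For the remaining clusters, Theorems~\ref{thm:size} and \ref{thm:crt} and
dominated convergence give
$$t\,\P(\rad_D\ge t,\ |K|>at^2)\longrightarrow
A\int_a^\infty s^{-3/2}\,\P\bigl(c_D\sqrt s\,\max\ee\ge1\bigr)\,ds .$$
As $a\to0$, the right side tends to $2Ac_D\,\E[\max\ee]$, and
$\E[\max\ee]=\sqrt{\pi/2}$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AB} M.~Aizenman and D.~J. Barsky. Sharpness of the phase transition in
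percolation models. \emph{Comm. Math. Phys.} 108 (1987).

\bibitem{Aldous} D.~Aldous. The continuum random tree III. \emph{Ann. Probab.}
21 (1993).

\bibitem{AV} T.~Antunovi\'c and I.~Veseli\'c. Sharpness of the phase transition
and exponential decay of the subcritical cluster size for percolation on
quasi-transitive graphs. \emph{J. Stat. Phys.} 130 (2008).

\bibitem{BA} D.~J. Barsky and M.~Aizenman. Percolation critical exponents under
the triangle condition. \emph{Ann. Probab.} 19 (1991).

\bibitem{BLPS} I.~Benjamini, R.~Lyons, Y.~Peres and O.~Schramm. Critical
percolation on any nonamenable group has no infinite clusters. \emph{Ann.
Probab.} 27 (1999).

\bibitem{BS} I.~Benjamini and O.~Schramm. Recurrence of distributional limits of
finite planar graphs. \emph{Electron. J. Probab.} 6 (2001).

\bibitem{BR} R.~N. Bhattacharya and R.~Ranga Rao. \emph{Normal approximation and
asymptotic expansions}. Wiley, 1976.

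\bibitem{BH} M.~R. Bridson and A.~Haefliger. \emph{Metric spaces of non-positive
curvature}. Springer, 1999.

\bibitem{BM} N.~Broutin and J.-F. Marckert. Asymptotics of trees with a
prescribed degree sequence and applications. \emph{Random Structures Algorithms}
44 (2014).

\bibitem{Cabezas} M.~Cabezas et al. Scaling limits of random walks on critical
percolation clusters. arXiv:2612.14042, 2026.

\bibitem{CI} M.~Campanino and D.~Ioffe. Ornstein--Zernike theory for the
Bernoulli bond percolation on $\Z^d$. \emph{Ann. Probab.} 30 (2002).

\bibitem{CM} X.~Chen and G.~Miermont. Long Brownian bridges in hyperbolic spaces
converge to Brownian trees. arXiv preprint, 2016.

\bibitem{ChoiSeo} I.~Choi and D.~Seo. Percolation in acylindrically hyperbolic
groups. arXiv preprint, 2025.

\bibitem{GK} B.~V. Gnedenko and A.~N. Kolmogorov. \emph{Limit distributions for
sums of independent random variables}. Addison-Wesley, 1954.

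\bibitem{Gonzalez} T.~F. Gonzalez. Clustering to minimize the maximum
intercluster distance. \emph{Theoret. Comput. Sci.} 38 (1985).

\bibitem{HS} T.~Hara and G.~Slade. The scaling limit of the incipient infinite
cluster in high-dimensional percolation II. \emph{J. Math. Phys.} 41 (2000).

\bibitem{HutchHyp} T.~Hutchcroft. Percolation on hyperbolic graphs. \emph{Geom.
Funct. Anal.} 29 (2019).

\bibitem{HutchL2} T.~Hutchcroft. The $L^2$ boundedness condition in nonamenable
percolation. \emph{Electron. J. Probab.} 25 (2020).

\bibitem{Kesten} H.~Kesten. On the number of self-avoiding walks. \emph{J. Math.
Phys.} 4 (1963).

\bibitem{KR} I.~Kortchemski and L.~Richier. The boundary of random planar maps
via looptrees. \emph{Ann. Fac. Sci. Toulouse Math.} 29 (2020).

\bibitem{Kozakova} I.~Koz\'akov\'a. Critical percolation of free product of
groups. \emph{Internat. J. Algebra Comput.} 18 (2008).

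\bibitem{KN} G.~Kozma and A.~Nachmias. The Alexander--Orbach conjecture holds in
high dimensions. \emph{Invent. Math.} 178 (2009).

\bibitem{LG} J.-F. Le~Gall. Uniqueness and universality of the Brownian map.
\emph{Ann. Probab.} 41 (2013).

\bibitem{OpenAI} OpenAI. Nonuniqueness of percolation on nonamenable
quasi-transitive graphs. Preprint, github.com/openai/math, September 2026.

\bibitem{Osin} D.~Osin. Acylindrically hyperbolic groups. \emph{Trans. Amer.
Math. Soc.} 368 (2016).

\bibitem{Spakulova} I.~\v{S}pakulov\'a. Critical percolation of virtually free
groups and other tree-like graphs. \emph{Ann. Probab.} 37 (2009).

\end{thebibliography}

\end{document}
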